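\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper, total={5.8in, 9in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bD}{\mathbf{D}}
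\newcommand{\bE}{\mathbf{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\NA}{\mathrm{NA}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\subjclass[2020]{32Q26, 32Q20, 14J45, 53C55}

\begin{document}

\title{A Kobayashi--Hitchin correspondence for Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a Monge--Amp\`ere equation on the total space of a Fano fibration with possibly singular fibres. It contains the K\"ahler--Einstein equation and Calabi's equation as extreme cases. Using convexity along geodesics, we prove that solutions are unique up to automorphisms, and that they exist if and only if the fibration is polystable with respect to valuations that are trivial on the base. We then consider families of K-semistable Fano varieties with smooth total space. Over a curve, we prove that such a family is polystable in the sense of Dervan and Sektnan if and only if the equation can be solved in all sufficiently adiabatic classes. Over a base of any dimension, stability implies solvability in these classes, and solvability implies semistability.
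\end{abstract}

\maketitle

\section{Introduction}

Two theorems have shaped the idea that canonical metrics detect algebro-geometric stability. The Kobayashi--Hitchin correspondence equates the existence of a Hermite--Einstein metric on a vector bundle with slope polystability \cite{NS,Don85,UY}. The theorem of Chen--Donaldson--Sun and Tian equates the existence of a K\"ahler--Einstein metric on a Fano manifold with K-polystability \cite{CDS,Tia}. A family of Fano varieties shares features of both situations, and one would like a single theory covering it.

Dervan and Sektnan began such a theory for general polarised fibrations \cite{DS1,DS2,DS3}. They defined \emph{polystability} of a fibration, and a canonical choice of fibrewise constant scalar curvature K\"ahler (cscK) metric called an \emph{optimal symplectic connection}. They conjectured that the two notions correspond, and proved that an optimal symplectic connection forces semistability. Hallam \cite{Hal} used geodesics to improve this to polystability with respect to product-type degenerations. In the direction of existence, McCarthy \cite{McC} related the isotrivial case to principal bundles, and Ortu \cite{Ort2} treated stable small deformations of a fibration that already has a solution.

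The algebraic half of this theory makes sense for singular fibrations, and has been studied there by Hattori \cite{Hat}. The analytic half does not. To write down the optimal symplectic connection equation one needs smooth cscK fibres with automorphism groups of constant dimension, or, in Ortu's extension \cite{Ort1}, a degeneration to a family of this kind. A pencil of cubic surfaces already violates these assumptions. In this paper we remove all of them for Fano fibrations. To do so, we no longer ask for the metric to be canonical on each fibre, and impose an elliptic equation on the total space instead.

By a \emph{Fano fibration} we mean a surjective morphism $\pi:X\to B$ with connected fibres between smooth complex projective varieties, such that $-K_X$ is relatively ample. We do not assume that $\pi$ is smooth, or even flat. Write $n=\dim B$ and $N=m+n=\dim X$. Let $B^\circ$ be the set of regular values of $\pi$, and put $X^\circ=\pi^{-1}(B^\circ)$. Fix a smooth positive volume form $\nu$ on $B$ of mass one, and an ample $\Q$-line bundle
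\[H=-K_{X/B}+\pi^*\Lambda .\]

\begin{definition}
A \emph{fibred K\"ahler--Einstein metric} in $c_1(H)$ is a closed positive current $\omega'\in c_1(H)$ with bounded potentials, which on $X^\circ$ is a K\"ahler metric satisfying
\begin{equation}\label{eq:FKE}
\Ric(\omega')=\omega'+\pi^*\gamma,\qquad \pi_*(\omega'^N)=(H^N)\,\nu
\end{equation}
for some $(1,1)$-form $\gamma$ on $B^\circ$.
\end{definition}

The form $\gamma$ is not prescribed. If $B$ is a point then \eqref{eq:FKE} is the K\"ahler--Einstein equation, and if $X=B$ it is the equation solved by Yau \cite{Yau}. For a projective bundle over a curve, its solutions are induced by Hermite--Einstein metrics (Example \ref{ex:bundle}). For smooth fibrations, its formal adiabatic limit is the optimal symplectic connection equation (Remark \ref{rem:OSC}).

Let $\Aut_0(\pi)$ be the identity component of the group of automorphisms of $X$ over $B$. Our first result shows that these metrics are canonical.

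\begin{theorem}\label{thmA}
Any two fibred K\"ahler--Einstein metrics in $c_1(H)$ differ by an element of $\Aut_0(\pi)$. If one exists, then $\Aut_0(\pi)$ is reductive.
\end{theorem}

Call a real valuation $v$ on $\C(X)$ \emph{horizontal} if it is trivial on $\C(B)$ and its log discrepancy $A(v)$ is finite. Let $S_H(v)$ be the expected vanishing order of $H$ along $v$, computed on the total space $X$. The valuations induced by tori in $\Aut_0(\pi)$, including the trivial valuation, are horizontal, and we call them \emph{product valuations}. We next solve the existence problem.

\begin{theorem}\label{thmB}
The class $c_1(H)$ contains a fibred K\"ahler--Einstein metric if and only if $A(v)\geq S_H(v)$ for every horizontal valuation $v$, with equality only for product valuations.
\end{theorem}

In particular, existence does not depend on $\nu$. We also show that it suffices to have $\delta(\pi,H)>1$, where $\delta(\pi,H)$ is the infimum of $A/S_H$ over nontrivial divisorial horizontal valuations.

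Now fix an ample line bundle $L$ on $B$, and consider the adiabatic polarisations $H_k=-K_{X/B}+k\pi^*L$ for $k\in\Q$.

\begin{corollary}\label{corC}
If one smooth fibre of $\pi$ is K-stable, then $c_1(H_k)$ contains a unique fibred K\"ahler--Einstein metric for all $k\gg0$.
\end{corollary}

Our main result is the following Kobayashi--Hitchin correspondence. The fibres may be singular, they need not admit K\"ahler--Einstein metrics, and their automorphism groups may jump.

\begin{theorem}\label{thmD}
Let $\pi:X\to B$ be a Fano fibration over a curve whose fibres are K-semistable $\Q$-Fano varieties. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $(X,-K_{X/B})\to(B,L)$ is polystable in the sense of Dervan--Sektnan;
\item $c_1(H_k)$ contains a fibred K\"ahler--Einstein metric for all $k\gg0$;
\item $c_1(H_k)$ contains one for some $k$ with $H_k$ ample.
\end{enumerate}
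\end{theorem}

Over a base of higher dimension, terms of lower order in $k$ enter, much as they do when slope stability is compared with Gieseker stability. In this case we prove:

\begin{theorem}\label{thmE}
Let $\pi:X\to B$ be a flat Fano fibration whose fibres are K-semistable $\Q$-Fano varieties, with $n\geq1$ arbitrary.
\begin{enumerate}[label=(\roman*)]
\item The fibration $(X,-K_{X/B})\to(B,L)$ is stable if and only if
\[\liminf_{k\to\infty}k\,(\delta(\pi,H_k)-1)>0.\]
In this case $c_1(H_k)$ contains a unique fibred K\"ahler--Einstein metric for all $k\gg0$.
\item If $c_1(H_k)$ contains a fibred K\"ahler--Einstein metric for arbitrarily large $k$, then the fibration is semistable.
\end{enumerate}
\end{theorem}

Along the way we show that, over a curve, polystability of these fibrations can be tested on degenerations which are themselves families of K-semistable Fano varieties. This confirms, in the setting of Theorem \ref{thmD}, the conjecture on Fano fibrations in \cite[\S1.4]{DS2}. We do not treat singular total spaces, and we do not prove convergence of the metrics as $k\to\infty$.

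The argument follows the pattern of \cite{Hal}: we prove convexity of a functional along geodesics, deduce uniqueness, and compute slopes along rays. Equation \eqref{eq:FKE} is modelled on the vortex equation of \cite{CGS,Mun}, applied to Donaldson's moment map for the Ding functional \cite{Don17}. The fibrewise normalised measure that we use occurs in Berman's relative K\"ahler--Ricci flow \cite{Ber}. The proof of Theorem \ref{thmB} adapts the variational method of Berman--Boucksom--Jonsson \cite{BBJ}, and has three further ingredients: the slope of our functional sees only the generic fibre, a curvature argument assembles fibrewise vector fields into a global one, and the destabilising ray is identified with a single valuation. Theorems \ref{thmD} and \ref{thmE} combine a version of the generic limit construction of Blum--Jonsson \cite{BlJ} with finite generation \cite{LXZ} and $\Theta$-reductivity \cite{ABHLX}. They also need a new inequality comparing degenerations that agree over the generic point of $B$.

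\subsection*{Outline}
Section \ref{sec:background} collects the results that we quote. In Section \ref{sec:convexity} we introduce the functional, and prove regularity and Theorem \ref{thmA}. Section \ref{sec:rays} computes its slope along rays and proves Theorem \ref{thmB}. In Section \ref{sec:adiabatic} we establish an inequality governing the limit $k\to\infty$, and deduce Corollary \ref{corC}. Section \ref{sec:polystability} relates valuations to fibration degenerations, proves Theorems \ref{thmD} and \ref{thmE}, and ends with examples.

\section{Background}\label{sec:background}

In the first three subsections, $(X,H)$ is any polarised manifold of dimension $N$. Limits over a degree $r$ are taken along $r=p!$, $p\to\infty$. We often omit pullbacks.

\subsection{K\"ahler geometry}\label{sec:kahler}

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and let $h$ be a metric on $H$ whose curvature is a K\"ahler form $\omega$. We write $\cE^1$ for the space of $\omega$-psh functions of finite energy, $\omega_\varphi=\omega+dd^c\varphi$, and $\MA(\varphi)=\omega_\varphi^N/(H^N)$. The Monge--Amp\`ere energy $\bE$ is the primitive of $\MA$ with $\bE(0)=0$. A \emph{psh path} is a family $U_t$ such that $U_{-\log|\tau|^2}(x)$ is $\omega$-psh in $(x,\tau)$. We use the following standard facts; see \cite{BBGZ,BBEGZ,Dar} and \cite[\S1]{BBJ}.

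The functional $\bE$ is concave, strictly increasing and $L^1$-upper semicontinuous. It is convex along psh paths, and \emph{geodesics} are the continuous psh paths along which it is affine. Any two points of $\cE^1$ are joined by a unique geodesic. This has constant speed for the Darvas metric $d_1$, and is uniformly Lipschitz in $t$ if the endpoints are bounded. Convergence in $d_1$ means convergence in $L^1$ together with convergence of $\bE$. We have $|\bE(\varphi)|\leq d_1(0,\varphi)$ and $|\sup\varphi|\leq C(1+d_1(0,\varphi))$. Sets on which $\sup\varphi$ is bounded above and $\bE$ is bounded below are relatively compact in $L^1$, and on them $\varphi\mapsto e^{-\varphi}$ is continuous from $L^1$ to every $L^p$ with $p<\infty$.

\begin{theorem}[Berndtsson]\label{thm:Bern}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \cite{Bn09,BP} Let $f:Y\to Z$ be a smooth projective morphism, and let $M$ be a line bundle on $Y$ with a locally bounded semipositive metric. If $f_*(K_{Y/Z}+M)$ is locally free and commutes with base change, its $L^2$-metric is Griffiths semipositive.
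\item \cite{Bn15}, \cite[Appendix C]{BBEGZ} Let $\phi_t$ be a psh path of finite energy metrics on $-K_Y$, where $Y$ is a Fano manifold. Then $-\log\int_Ye^{-\phi_t}$ is convex. If it is affine and the path is locally bounded, there is a holomorphic one-parameter group $(\sigma_z)_{z\in\C}$ of automorphisms of $Y$ with $\sigma_z^*dd^c\phi_t=dd^c\phi_{t+\operatorname{Re}z}$.
\end{enumerate}
\end{theorem}

\subsection{K-stability}

The log discrepancy $A$ is lower semicontinuous on the space of valuations. It is the supremum of $\sum_i v(D_i)A(D_i)$ over log smooth pairs $(Y,\sum D_i)$ over $X$ \cite{JM}. If $A(v)<\infty$, set
\begin{gather*}
\cF_v^\lambda H^0(X,rH)=\{s:v(s)\geq\lambda\},\qquad
S_r(v)=\frac{\int_0^\infty\dim\cF_v^\lambda H^0(X,rH)\,d\lambda}{r\,h^0(X,rH)},\\
S_H(v)=\lim_rS_r(v),\qquad \beta_H(v)=A(v)-S_H(v).
\end{gather*}
Such a $v$ has linear growth: $v(s)\leq c\,rA(v)$ for all $s\neq0$, where $c$ depends only on $(X,H)$ \cite{BlJ}.

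\begin{lemma}\label{lem:uniform}
Given $\epsilon>0$, for all $r\gg0$ we have $S_r(v)\geq S_H(v)-\epsilon A(v)$ for every $v$.
\end{lemma}

\begin{proof}
Let $\mathfrak a_t$ be the base ideal of $\cF_v^{qt}H^0(X,qH)$. The spaces $H^0(X,pqH\otimes\overline{\mathfrak a_t^p})$ lie in $\cF_v^{pqt}$ and form a graded linear series. By the uniform Fujita approximation theorem \cite[\S5]{BlJ}, the integral over $t$ of its normalised volume is at least $S_H(v)-c'A(v)/q$, with $c'$ independent of $v$ and $q$. Fix $q$ large. The ideals $\mathfrak a_t$ then lie in a bounded family, so the normalised dimensions converge to the volumes uniformly as $p\to\infty$. Since only $t\leq cA(v)$ contributes, the claim follows.
\end{proof}

A $\Q$-Fano variety $Y$ is K-semistable if and only if $\beta_{-K_Y}\geq0$ \cite{Fuj,Li17,BlJ}. We need the following results about such varieties.

\begin{theorem}\label{thm:K}
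Let $Y$ be a K-semistable $\Q$-Fano variety.
\begin{enumerate}[label=(\roman*)]
\item \cite{LX14,LWX,BX,Fuj} A normal test configuration of $(Y,-K_Y)$ with $\DF=0$ is special, and its central fibre is K-semistable. These test configurations correspond to the $\Z$-valued valuations $v$ with $\beta(v)=0$. For the polarisation $-K_{\Y/\C}$, the associated filtration is $\cF_v$ shifted by $-rA(v)$ in degree $r$.
\item \cite{BLX,LXZ} Every valuation with $\beta(v)=0$ is quasi-monomial, and the associated graded algebra of the anticanonical ring is finitely generated.
\item \cite{ABHLX} Consider a $\Q$-Gorenstein family of K-semistable $\Q$-Fano varieties over a discrete valuation ring $R$ essentially of finite type over $\C$. Any test configuration of the generic fibre as in (i) extends to a $\C^*$-equivariant family of the same kind over $\mathbb A^1_R$.
\item \cite{Jia} The Cartier index of $K_Y$ is bounded in terms of $\dim Y$ and $(-K_Y)^{\dim Y}$.
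\item \cite{BlJ} There are numbers $0<\delta_r\leq1$ tending to $1$ such that $(Y,\delta_r\Delta)$ is log canonical whenever $\Delta=\frac1{r\rho}\sum_{j=1}^\rho\operatorname{div}(s_j)$ for a basis $s_1,\dots,s_\rho$ of $H^0(Y,-rK_Y)$.
\end{enumerate}
\end{theorem}

\subsection{Non-Archimedean potentials}\label{sec:NA}

A \emph{ray} will mean a psh path $U:(0,\infty)\to\cE^1$ with $\sup U_t=O(1+t)$. If a functional $\mathbf F$ is convex along $U$, we write $\mathbf F'(U)=\lim_{t\to\infty}\mathbf F(U_t)/t$. The generic Lelong numbers of $U$ along divisors over $X\times\{0\}$ define a finite energy potential $U^\NA$ on the Berkovich space of $X$. It is the decreasing limit, over $p=2^j$, of the functions
\[\psi_p(v)=-p^{-1}\,\widetilde v(\mathfrak b_p).\]
Here we have normalised $U\leq0$ near $\tau=0$, the ideal $\mathfrak b_p$ is the multiplier ideal of $pU$, and $\widetilde v$ is the Gauss extension of $v$ with $\widetilde v(\tau)=1$. The ideal $\mathfrak b_p$ is algebraic, $\C^*$-invariant and cosupported on $X\times\{0\}$. These facts and the next theorem are in \cite[\S\S4--6]{BBJ}, where potentials and time are half of ours.

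\begin{theorem}[\cite{BBJ}]\label{thm:BBJ}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every ray satisfies $\bE'(U)\leq\bE(U^\NA)$.
\item Given $\varphi\in\cE^1$ and a finite energy potential $\psi$, there is a largest ray from $\varphi$ with $U^\NA=\psi$. It is a geodesic, called \emph{maximal}. A geodesic ray is maximal if and only if equality holds in (i).
\item If $X$ is Fano and $H=-K_X$, the slope at infinity of $-\log\int_Xe^{-U_t}dV$ is the infimum of $A+U^\NA$ over divisorial valuations.
\end{enumerate}
\end{theorem}

Here and below, the trivial valuation counts as divisorial. If $v$ has linear growth, the Dirac mass at $v$ has finite energy, equal to $S_H(v)$. It is therefore the Monge--Amp\`ere measure of a unique potential $\psi_v$ with $\psi_v(v)=0$, and $\bE(\psi_v)=S_H(v)$. This $\psi_v$ is the Fubini--Study potential of $\cF_v$ \cite{BJ22,BJ25}. For any finite energy potential $\psi$, put
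\[J_v(\psi)=S_H(v)+\psi(v)-\bE(\psi).\]

\begin{theorem}[\cite{BJ22,BJ25}]\label{thm:BJ}
We have $J_v(\psi)\geq0$. If $J_{v_j}(\psi)\to0$, then $v_j$ converges to a valuation $v$ of linear growth, $S_H(v_j)\to S_H(v)$, and $\psi-\psi_v$ is constant.
\end{theorem}

Indeed, $J_v(\psi)$ dominates the quasi-metric between the Dirac mass at $v$ and $\MA(\psi)$, and this quasi-metric defines the strong topology on measures of finite energy \cite[\S10]{BJ22}. So the Dirac masses at the $v_j$ converge strongly to $\MA(\psi)$, which must then be a Dirac mass.

\subsection{Stability of fibrations}

We recall the definitions of \cite{DS2} in the form given in \cite[\S2.4]{Hal}. Let $\pi$ be a flat Fano fibration, polarised by $H_0=-K_{X/B}$. A \emph{fibration degeneration} $(\X,\cH)$ is a $\C^*$-equivariant projective morphism $\X\to B\times\C$ with connected fibres and flat over $\C$, together with an equivariant $\Q$-line bundle $\cH$ that is ample over $B\times\C$, and an identification of the fibre over $1\in\C$ with $(X,H_0)$. Normalisation does not increase the Donaldson--Futaki invariant, so we always take $\X$ normal. We use the same symbols for the compactification over $B\times\PP^1$. There is an expansion
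\[\DF(\X,\cH+kL)=k^nW_0(\X,\cH)+k^{n-1}W_1(\X,\cH)+O(k^{n-2}),\]
in which $W_0$ is a positive multiple of the Donaldson--Futaki invariant of the general fibre $(\X_b,\cH_b)$. When $L^n\cdot\cH^{m+1}=0$, the intersection formula of \cite{DS2} becomes
\begin{equation}\label{eq:W1}
W_1(\X,\cH)=\binom N{n-1}L^{n-1}\cdot\Big(\frac m{m+2}\cH^{m+2}+K_{\X/B\times\PP^1}\cdot\cH^{m+1}\Big).
\end{equation}

\begin{definition}
The fibration is \emph{semistable} if $W_0\geq0$ for all degenerations, and $W_1\geq0$ whenever $W_0=0$. It is \emph{polystable} (respectively \emph{stable}) if, in addition, every degeneration with $W_0=W_1=0$ is a product (respectively is trivial) over the complement of a subset of $B$ of codimension at least two. A \emph{product} is a degeneration induced by a one-parameter subgroup of $\Aut_0(\pi)$.
\end{definition}

\section{Convexity along geodesics and applications to uniqueness}\label{sec:convexity}

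From now on $\pi:X\to B$ is a Fano fibration and $H=-K_{X/B}+\pi^*\Lambda$ is ample. The group $G=\Aut_0(\pi)$ acts canonically on $H$, so it is linear algebraic. We fix a maximal torus $T\subset G$ with compact part $T_c$, and choose the metric $h$ to be $T_c$-invariant. Pulling back the metric $he^{-\varphi}$ defines an action $\varphi\mapsto g\cdot\varphi$ of $G$ on $\cE^1$ by isometries.

\subsection{The functional}

Choose a smooth metric on $\Lambda$. Together with $h$ it gives a metric on $-K_{X/B}$, and hence a volume form $dV_b$ on each smooth fibre $X_b$. Using $\nu$ as well, we get a smooth positive volume form $dV$ on $X$, equal to $dV_b\wedge\pi^*\nu$ on $X^\circ$. Define
\begin{gather*}
u_\varphi(b)=-\log\int_{X_b}e^{-\varphi}dV_b,\qquad \mu_\varphi=e^{-\varphi+u_\varphi}dV,\\
\bL(\varphi)=\int_Bu_\varphi\,\nu,\qquad\bD=\bL-\bE.
\end{gather*}
Then $\pi_*\mu_\varphi=\nu$. The measure $\mu_\varphi$ is unchanged if we add to $\varphi$ a function from the base. Also $u_{g\cdot\varphi}=u_\varphi$ for $g\in G$, because $e^{-g\cdot\varphi}dV_b=g^*(e^{-\varphi}dV_b)$.

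\begin{lemma}\label{lem:L}
There is a constant $C$ with $u_\varphi\leq\sup\varphi+C$. The functional $\bL$ is finite on $\cE^1$, is $L^1$-continuous on $d_1$-bounded sets, and is convex along psh paths in $\cE^1$. Consequently $\bD$ is convex along geodesics.
\end{lemma}

\begin{proof}
Since $\omega^m\wedge\pi^*\nu\leq C\,dV$ on $X$, the masses $\int_{X_b}dV_b$ are bounded below by a positive constant. This gives the first claim. Jensen's inequality gives $\bL(\varphi)\geq-\log\int_Xe^{-\varphi}dV>-\infty$.

If $\varphi_j\to\varphi$ in $L^1$ within a $d_1$-bounded set, then $e^{-\varphi_j}\to e^{-\varphi}$ in $L^1(dV)$. Hence $e^{-u_{\varphi_j}}\to e^{-u_\varphi}$ in $L^1(\nu)$. These functions have a common positive lower bound, so their logarithms also converge in $L^1(\nu)$.

For a smooth potential $\varphi\leq0$ we have
\[\int_X(-\varphi)\,\omega_\varphi^j\wedge\omega^{m-j}\wedge\pi^*\nu\leq C\int_X(-\varphi)\,\omega_\varphi^j\wedge\omega^{N-j}\leq -C'\bE(\varphi).\]
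By monotone approximation, each $\varphi\in\cE^1$ therefore has finite energy on almost every fibre. Applying this at rational times, and using convexity of the energy, we see that a psh path in $\cE^1$ restricts to a psh path of finite energy on almost every fibre. Convexity of $\bL$ follows by integrating Theorem \ref{thm:Bern}(ii) over $B$.
\end{proof}

\begin{proposition}\label{prop:EL}
For $\varphi\in\cE^1$ the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\varphi$ minimises $\bD$;
\item $\MA(\varphi)=\mu_\varphi$;
\item $\omega_\varphi$ is a fibred K\"ahler--Einstein metric.
\end{enumerate}
They also hold if $\varphi$ is $T_c$-invariant and minimises $\bD$ among $T_c$-invariant potentials.
\end{proposition}

\begin{proof}
Assume (i), let $f$ be continuous, and let $P$ denote the $\omega$-psh envelope. Since $\bL$ is increasing, the function $\bL(\varphi+tf)-\bE(P(\varphi+tf))$ is minimal at $t=0$. By dominated convergence and the differentiability of $\bE\circ P$ \cite{BBGZ}, its derivative there is $\int f\mu_\varphi-\int f\MA(\varphi)$. This proves (ii). In the invariant case both measures are $T_c$-invariant, so it suffices to use invariant $f$.

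Assume (ii). By Lemma \ref{lem:L}, $\mu_\varphi\leq Ce^{-\varphi}dV$ has a density in $L^2$, so $\varphi$ is continuous by Ko\l odziej's theorem \cite{Kol}. Theorem \ref{thm:Bern}(i) with $M=-K_{X/B}$ shows that $dd^cu_\varphi$ is bounded below on $B^\circ$ by minus the curvature of $\Lambda$. Being bounded above, $u_\varphi$ extends to a quasi-psh function on $B$.

The density of $\mu_\varphi$ is thus $e^{\psi^+-\psi^-}$, where $\psi^+=\pi^*u_\varphi$ and $\psi^-=\varphi$ are quasi-psh and $\psi^-$ is bounded. For such densities the Laplacian of the solution is bounded \cite[Appendix B]{BBEGZ}. In particular $\varphi\in C^{1,\alpha}$, and the density is positive and locally H\"older continuous on $X^\circ$. By \cite{Wan}, $\varphi\in C^{2,\alpha}_{\rm loc}(X^\circ)$. On $B^\circ$ the function $u_\varphi$ is as regular as $\varphi$, so Schauder estimates show that $\varphi$ is smooth on $X^\circ$. Taking the Ricci form of (ii) gives (iii).

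Conversely, (iii) says that $\log(\MA(\varphi)/\mu_\varphi)$ is pluriharmonic, hence constant, on each smooth fibre. It vanishes because both measures push forward to $\nu$. Neither measure charges $X\setminus X^\circ$, so (ii) holds.

Finally assume (ii), so that $\varphi$ is bounded. Let $\varphi_t$ be the geodesic from $\varphi$ to another bounded potential, with initial velocity $\dot\varphi$. At $t=0$, the right derivative of $\bL(\varphi_t)$ is $\int\dot\varphi\,\mu_\varphi$. By concavity, that of $\bE(\varphi_t)$ is at most $\int\dot\varphi\,\MA(\varphi)$. So the convex function $\bD(\varphi_t)$ is nondecreasing. Bounded potentials are dense in $\cE^1$, and (i) follows.
\end{proof}

\subsection{Uniqueness}

For a torus $T'\subset G$ write $\ft'=\Hom(\C^*,T')\otimes\R$. For $\xi\in\ft'$ and $z\in\C$, let $\exp(z\xi)\in T'$ be the element whose pullback multiplies vectors of weight $\alpha$ by $e^{z\langle\alpha,\xi\rangle/2}$.

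\begin{proposition}\label{prop:flat}
Let $\varphi_t$ be a geodesic segment or ray, starting at $t=0$, which consists of minimisers of $\bD$. Then there are a torus $T'\subset G$ whose compact part fixes $\varphi_0$, an element $\xi\in\ft'$ and a constant $c$ such that $\varphi_t=\exp(t\xi)\cdot\varphi_0+ct$.
\end{proposition}

\begin{proof}
We may assume that the path is defined at $t=1$. Each $\varphi_t$ is continuous on $X$ and smooth on $X^\circ$. The functions $u_{\varphi_t}(b)$ are convex in $t$ and continuous in $b\in B^\circ$, and their integral $\bL(\varphi_t)$ is affine. Hence $u_{\varphi_t}(b)=u_{\varphi_0}(b)+c_bt$ for every $b\in B^\circ$. Theorem \ref{thm:Bern}(ii) gives one-parameter groups $\sigma^b_z$ of automorphisms of the smooth fibres. Comparing total masses on $X_b$, we obtain
\begin{equation}\label{eq:fibreflow}
\varphi_{\operatorname{Re}z}|_{X_b}=\sigma_z^b\cdot(\varphi_0|_{X_b})+c_b\operatorname{Re}z .
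\end{equation}

We first show that $\sigma^b_z$ is holomorphic in $b$. Choose $r$ so that $K_{X/B}+rH$ is very ample on the smooth fibres. Let $h_t$ be the $L^2$-metric defined by $\varphi_t$ on the bundle $\pi_*(K_{X/B}+rH)$ over $B^\circ$. By \eqref{eq:fibreflow}, $\sigma^b_{iy}$ acts unitarily for $h_0$ when $y\in\R$, and
\[h_t=h_0(e^{-t\Xi_b}\,\cdot\,,\cdot)\]
for a self-adjoint endomorphism $\Xi_b$. Up to a scalar, $\sigma^b_z$ acts on sections by $e^{z\Xi_b/2}$. The metrics $h_0$ and $h_1$ are smooth in $b$, hence so is $\Xi=-\log(h_0^{-1}h_1)$. Thus $h_{\operatorname{Re}z}$ is a smooth metric over the product of $B^\circ$ with a strip.

By Theorem \ref{thm:Bern}(i), its curvature $\Theta$ is Griffiths semipositive. In a holomorphic frame pulled back from $B^\circ$, the connection form takes the value $-\Xi/2$ on $\partial_z$. It follows that $\Theta(\partial_z,\partial_{\bar z})=0$, and that $\Theta(\partial_z,\bar\zeta)=\pm\frac12\bar\partial_{\bar\zeta}\Xi$ for $\zeta$ tangent to $B^\circ$. For each vector $s$, apply the Cauchy--Schwarz inequality to the semipositive form $\langle\Theta(\cdot,\cdot)s,s\rangle$. This gives $\langle\Theta(\partial_z,\bar\zeta)s,s\rangle=0$ for all $s$, so $\Xi$ is holomorphic. The groups $\sigma^b_z$ therefore define a holomorphic action $\sigma_z$ on $X^\circ$.

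Next we extend this action to $X$. By \eqref{eq:fibreflow}, $\sigma_{iy}$ preserves the metric $he^{-\varphi_0}$ on $H|_{X^\circ}$. It therefore preserves the space of bounded holomorphic sections of $qH$ on $X^\circ$, which is $H^0(X,qH)$, together with its supremum norm. Taking $qH$ very ample, we see that $\sigma_{iy}$ extends to $X$ and generates a compact torus in $G$ fixing $\varphi_0$. Let $T'$ be its complexification. Then $\sigma_z=\exp(z\xi)$ for some $\xi\in\ft'$.

The potentials $\varphi_t$ and $\sigma_t\cdot\varphi_0$ both solve $\MA(\varphi)=\mu_\varphi$. They differ by the function $c_bt$ on the base, so their Monge--Amp\`ere measures agree. Uniqueness for the Monge--Amp\`ere equation shows that $c_b$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By convexity, the geodesic joining two minimisers consists of minimisers. Proposition \ref{prop:flat} then gives uniqueness up to $G$.

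Let $\omega_\varphi$ be a solution, with stabiliser $K\subset G$. Since $u_{g\cdot\varphi}=u_\varphi$, the group $K$ fixes $\varphi$. It thus preserves the supremum norm on $H^0(X,qH)$, and is compact. Applying Proposition \ref{prop:flat} to $\varphi$ and $g\cdot\varphi$ shows that every $g\in G$ lies in $K\exp(i\operatorname{Lie}K)$. So $K$ is Zariski dense, and $G$ is reductive.
\end{proof}

\section{Geodesic rays and existence}\label{sec:rays}

\subsection{Product valuations}

Let $v$ be a horizontal valuation invariant under a torus $T'\subset G$, and let $\xi\in\ft'$. The \emph{twist} $\xi*v$ is the invariant valuation with $(\xi*v)(f)=v(f)+\langle\alpha,\xi\rangle$ for rational functions $f$ of weight $\alpha$. It is again horizontal. The product valuations are the twists $\wt_\xi$ of the trivial valuation. For a section $s$ of $rH$ of weight $\alpha$, we have
\begin{equation}\label{eq:twist}
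(\xi*v)(s)-rA(\xi*v)=v(s)-rA(v)+\langle\alpha,\xi\rangle.
\end{equation}
This is the formula of \cite{Li22,XZ} for the canonical linearisation of $-K_X$; line bundles from $B$ play no role for horizontal valuations. Averaging over a basis of weight vectors shows that $\beta_H(\wt_\xi)$ is linear in $\xi$, and that
\begin{equation}\label{eq:betatwist}
\beta_H(\xi*v)=\beta_H(v)+\beta_H(\wt_\xi).
\end{equation}

If $\varphi$ is bounded and invariant under the compact part of $T'$, then $U_t=\exp(t\xi)\cdot\varphi$ is a geodesic. Up to a bounded error, it equals $r^{-1}\log\sum_ie^{t\langle\alpha_i,\xi\rangle}|s_i|_h^2$ for a basis $s_i$ of weight vectors. By \eqref{eq:twist},
\begin{equation}\label{eq:productray}
U^\NA=\psi_{\wt_\xi}-A(\wt_\xi).
\end{equation}

\subsection{The slope formula}

\begin{proposition}\label{prop:slope}
For every ray $U$,
\[\bL'(U)=\inf\{A(v)+U^\NA(v):v\text{ horizontal}\}.\]
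If $U$ is $T_c$-invariant, the infimum may be taken over $T$-invariant divisorial horizontal valuations.
\end{proposition}

\begin{proof}
Subtracting an affine function of $t$, we may assume $U\leq0$. Let $\mathfrak b_p$ and $\psi_p$ be as in Section \ref{sec:NA}. Choose a $\C^*$-equivariant log resolution of $\mathfrak b_p$ and $\tau$ on $X\times\C$, with central fibre $\sum_ie_iE_i$. Put
\[\ell_p=\min_{E_i\text{ dominates }B}\frac{A_{X\times\C}(E_i)-p^{-1}\ord_{E_i}\mathfrak b_p}{e_i}-1 .\]
If $v$ is horizontal, every $E_i$ containing the centre of $\widetilde v$ dominates $B$. Moreover
\[\sum_ie_i\widetilde v(E_i)=1,\qquad A(v)+1\geq\sum_i\widetilde v(E_i)A_{X\times\C}(E_i).\]
Hence $A(v)+\psi_p(v)\geq\ell_p$. Equality holds for the restriction to $\C(X)$ of $e_i^{-1}\ord_{E_i}$, where $E_i$ achieves the minimum. This restriction is divisorial and horizontal. If $U$ is $T_c$-invariant, we can take the resolution to be $T$-equivariant, and then the restriction is $T$-invariant. Since $\psi_p$ decreases to $U^\NA$, each infimum in the statement equals $\ell:=\inf_p\ell_p$.

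For almost every $b\in B^\circ$, the following three properties hold for all $p=2^j$.
\begin{enumerate}[label=(\alph*)]
\item The restriction $U|_{X_b}$ is a ray of finite energy. This was shown in the proof of Lemma \ref{lem:L}.
\item The multiplier ideal of $pU|_{X_b}$ is the restriction of $\mathfrak b_p$. One inclusion is the Ohsawa--Takegoshi theorem, and the other holds almost everywhere by Fubini's theorem.
\item The chosen resolution restricts to a log resolution over $X_b\times\C$, on which only the $E_i$ dominating $B$ appear. This is generic smoothness.
\end{enumerate}
For such $b$, the computation above applies on $X_b$ and gives the same numbers $\ell_p$. By Theorem \ref{thm:BBJ}(iii), the convex function $u_{U_t}(b)$ has slope $\ell$ at infinity. Monotone convergence of its difference quotients yields $\bL'(U)=\ell$.
\end{proof}

\subsection{Existence}

The next theorem contains Theorem \ref{thmB}.

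\begin{theorem}\label{thm:existence}
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $c_1(H)$ contains a fibred K\"ahler--Einstein metric;
\item $\beta_H\geq0$ on horizontal valuations, with equality only for product valuations;
\item $\beta_H\geq0$ on $T$-invariant horizontal valuations, with equality only for the $\wt_\xi$ with $\xi\in\ft$.
\end{enumerate}
If $\delta(\pi,H)>1$, then these conditions hold and the metric is unique.
\end{theorem}

\begin{proof}
\emph{(i) implies (ii).} Let $\varphi$ minimise $\bD$ and let $v$ be horizontal. Let $U$ be the maximal ray from $\varphi$ with $U^\NA=\psi_v$. Then $\bE'(U)=S_H(v)$, and Proposition \ref{prop:slope} gives $\bL'(U)\leq A(v)$. Hence $0\leq\bD'(U)\leq\beta_H(v)$.

If $\beta_H(v)=0$, the convex function $\bD(U_t)$ is nonincreasing, so every $U_t$ is a minimiser. By Proposition \ref{prop:flat} and \eqref{eq:productray}, $\psi_v-\psi_{\wt_\xi}$ is constant for some $\xi$. Taking Monge--Amp\`ere measures gives $v=\wt_\xi$.

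\smallskip
\emph{(ii) implies (iii).} Suppose that $v$ is $T$-invariant and is induced by another torus $T'$. The stabiliser of $v$ in $G$ is an algebraic subgroup containing both $T$ and $T'$, and $T$ is a maximal torus of it. Conjugating $T'$ into $T$ inside this stabiliser shows that $v=\wt_\xi$ for some $\xi\in\ft$.

\smallskip
\emph{Either (iii) or $\delta(\pi,H)>1$ implies (i).} All potentials and rays in this part are $T_c$-invariant. For any ray $U$ and any horizontal $v$,
\begin{equation}\label{eq:split}
A(v)+U^\NA(v)-\bE(U^\NA)=\beta_H(v)+J_v(U^\NA).
\end{equation}
Both terms on the right are nonnegative when $v$ is divisorial and $T$-invariant. So Proposition \ref{prop:slope} gives
\begin{equation}\label{eq:chain}
\bL'(U)\geq\bE(U^\NA)\geq\bE'(U).
\end{equation}
Apply this to the rays $\exp(\pm t\xi)\cdot0$ with $\xi\in\ft$, along which $\bL$ is constant and $\bE$ is linear. We find that $\bE$ is constant along them. Since $\bE(g\cdot\varphi)-\bE(g\cdot0)=\bE(\varphi)$, the functional $\bD$ is invariant under $T$. It is also invariant under the addition of constants.

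Take a minimising sequence $\varphi_j$ with $\bD(\varphi_j)\leq\bD(0)$. Acting by $T\times\R$, we may assume that
\begin{equation}\label{eq:closest}
\ell_j:=d_1(0,\varphi_j)\leq d_1(0,g\cdot\varphi_j+c)+1\qquad\text{for all }(g,c)\in T\times\R.
\end{equation}
If $\ell_j$ has a bounded subsequence, then $L^1$-compactness and lower semicontinuity of $\bD$ produce a minimiser, and Proposition \ref{prop:EL} gives (i). We therefore suppose that $\ell_j\to\infty$, and derive a contradiction.

Let $U^j$ be the unit speed geodesic from $0$ to $\varphi_j$. Then $\bE(U^j_t)=e_jt$ with $|e_j|\leq1$. By convexity, $\sup U^j_t\leq Ct$ and $\bD(U^j_t)\leq\bD(0)$. These paths are convex in $t$ and locally bounded in $L^1$, so they are locally equicontinuous in $L^1$. After passing to a subsequence, $e_j\to e$ and $U^j$ converges locally uniformly in $L^1$ to a ray $U$. By semicontinuity of $\bE$ and Lemma \ref{lem:L},
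\[\sup U_t\leq Ct,\qquad\bE(U_t)\geq et,\qquad\bL(U_t)\leq\bD(0)+et.\]
Hence all three terms in \eqref{eq:chain} equal $e$. The nonnegative convex function $\bE(U_t)-et$ has slope zero at infinity and tends to zero as $t\to0$, so it vanishes. Therefore $U^j_t\to U_t$ in $d_1$, and $U$ is a maximal geodesic ray from $0$.

By Proposition \ref{prop:slope} and \eqref{eq:split}, there are $T$-invariant divisorial horizontal valuations $v_j$ with $\beta_H(v_j)\to0$ and $J_{v_j}(U^\NA)\to0$. By Theorem \ref{thm:BJ} they converge to a valuation $v$ such that $U^\NA-\psi_v$ is constant, and
\[A(v)\leq\liminf A(v_j)=\lim S_H(v_j)=S_H(v).\]
The limit $v$ is horizontal and $T$-invariant. Under (iii), it follows that $v=\wt_\xi$ with $\xi\in\ft$. If instead $\delta(\pi,H)>1$, then $S_H(v_j)\to0$, so $v$ is trivial and the same conclusion holds with $\xi=0$.

By \eqref{eq:productray}, there is a constant $c$ such that $U$ and $U^\xi_t=\exp(t\xi)\cdot0+ct$ have the same non-Archimedean potential. Proposition \ref{prop:slope} gives $e=\bL'(U)=\bL'(U^\xi)=c$. Maximality gives $U^\xi\leq U$, and both rays have energy $ct$, so they coincide. But then
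\[d_1(0,\exp(-2\xi)\cdot\varphi_j-2c)=d_1(U_2,\varphi_j)\leq d_1(U_2,U_2^j)+\ell_j-2 ,\]
which contradicts \eqref{eq:closest} for large $j$.

\smallskip
Finally, if $\delta(\pi,H)>1$ then $T$ is trivial, since $\beta_H(\wt_\xi)$ cannot be positive for both $\xi$ and $-\xi$. By Theorem \ref{thmA}, the group $G$ is trivial and the metric is unique.
\end{proof}

\section{An adiabatic inequality}\label{sec:adiabatic}

We now study the classes $H_k$, assuming $m,n\geq1$. After rescaling $k$, we may take $L$ very ample. Let $X_\eta$ be the generic fibre, a Fano manifold over $\K=\C(B)$, and put $V=(-K_{X_\eta})^m$. A horizontal valuation $v$ is a valuation on $X_\eta$. Write $S_\eta(v)$ and $\beta_\eta(v)$ for its invariants with respect to $-K_{X_\eta}$. If $\bar v$ is an extension of $v$ to $X_{\bar\K}$, then $\cF_v\otimes\bar\K\subset\cF_{\bar v}$, so
\begin{equation}\label{eq:extension}
S_\eta(v)\leq S(\bar v),\qquad A(v)=A(\bar v).
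\end{equation}

Let $\cR_r=\pi_*(-rK_{X/B})$. The valuation $v$ defines saturated subsheaves $\cF^\lambda_v\cR_r\subset\cR_r$. They vanish for $\lambda>c_0rA(v)$, where $c_0$ depends only on $X_\eta$. Writing $\cG(a)=\cG\otimes L^a$, we have
\[\cF_v^\lambda H^0(X,rH_k)=H^0(B,\cF^\lambda_v\cR_r(rk)).\]
Let $B_j$ be a very general intersection of $j$ members of $|L|$, and let $C=B_{n-1}$. For a sheaf $\cG$, write $h_C(\cG)=h^0(C,\cG|_C)$. When $H_k$ is ample, define
\begin{align*}
\Phi_k(v)&=(H_k^N)\,\beta_{H_k}(v),\\
\sigma_{r,k}(v)&=\frac{(m+1)!}{r^{m+2}}\int_0^\infty h_C(\cF_v^\lambda\cR_r(rk))\,d\lambda,\\
\Phi^C_k(v)&=A(v)\,(H_k^{m+1}\cdot L^{n-1})-\limsup_r\sigma_{r,k}(v).
\end{align*}
If $n=1$, then $C=B$ and $\Phi_k^C=\Phi_k$.

\begin{proposition}\label{prop:adiabatic}
Fix $k$ with $H_k$ ample. There is a constant $c_k$ such that, for all horizontal $v$ and all rational $s\geq1$, we have $\Phi^C_k(v)\geq-c_kA(v)$ and
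\[\Phi_{k+s}(v)\geq\binom Nns^n(L^n)V\beta_\eta(v)+\binom N{n-1}s^{n-1}\Phi^C_k(v)-c_ks^{n-2}A(v).\]
\end{proposition}

\begin{proof}
Let $\cG=\cF_v^\lambda\cR_r(rk)$. Repeated use of the restriction sequences
\[0\to\cG|_{B_j}(a-1)\to\cG|_{B_j}(a)\to\cG|_{B_{j+1}}(a)\to0\]
gives
\[h^0(B,\cG(rs))\leq\sum_{j=0}^n\binom{rs+j-1}jh^0(B_j,\cG|_{B_j}).\]
Integrate over $\lambda$, multiply by $N!/r^{N+1}$, and let $r\to\infty$. The left side tends to $(H_{k+s}^N)S_{H_{k+s}}(v)$. On the right, the term $j=n$ tends to $\binom Nns^n(L^n)VS_\eta(v)$. The term $j=n-1$ has limit superior $\binom N{n-1}s^{n-1}\limsup_r\sigma_{r,k}(v)$.

For every $j$, the number $h^0(B_j,\cG|_{B_j})$ is at most $h^0(\pi^{-1}B_j,rH_k)=O(r^{N-j})$, and it vanishes for $\lambda>c_0rA(v)$. So the $j$th term is $O(s^jA(v))$, uniformly in $v$. For $j=n-1$ this proves the first claim. The second follows on subtracting from
\[A(v)(H_{k+s}^N)=A(v)\sum_{j=0}^n\binom Njs^j(H_k^{N-j}\cdot L^j).\qedhere\]
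\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
A K-stable fibre is uniformly K-stable \cite{LXZ}, and then so is $X_{\bar\K}$ \cite{BL}. By \eqref{eq:extension}, there is an $\epsilon>0$ with $\beta_\eta\geq\epsilon A$. Proposition \ref{prop:adiabatic} gives $\epsilon'>0$ such that $\Phi_{k+s}\geq\epsilon's^nA$ for all large $s$. Hence $\delta(\pi,H_{k+s})>1$, and Theorem \ref{thm:existence} applies.
\end{proof}

\section{Valuations associated to fibration degenerations and polystability}\label{sec:polystability}

In this section $\pi$ is flat, and all its fibres are K-semistable $\Q$-Fano varieties. Then $W_0\geq0$ for every fibration degeneration. The sheaves $\cR_r$ are locally free and commute with base change, and $\beta_\eta\geq0$ by \eqref{eq:extension}.

\subsection{The weight of a valuation}

Call a horizontal valuation \emph{neutral} if $\beta_\eta(v)=0$. Writing $\deg\cG=c_1(\cG)\cdot L^{n-1}$, we set
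\[d_r(v)=\sum_\lambda(\lambda-rA(v))\deg\gr^\lambda_v\cR_r,\qquad W(v)=-\lim_r\frac{(m+1)!}{r^{m+2}}\,d_r(v).\]

\begin{proposition}\label{prop:weight}
Let $v$ be neutral. Then the limit $W(v)$ exists, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $v$ is $\Z$-valued. Then $v$ induces a fibration degeneration $(\X^v,\cH^v)$ with
\[W_0=0,\qquad W_1=2\binom N{n-1}W(v).\]
Over the complement of a subset of $B$ of codimension at least two, this is a $\Q$-Gorenstein family of K-semistable $\Q$-Fano varieties, and $\cH^v=-K_{\X^v/B\times\C}$. Moreover,
\begin{equation}\label{eq:upper}
\Phi_k(v)\leq\binom N{n-1}k^{n-1}W(v)+O(k^{n-2}).
\end{equation}
\item The valuation $v=v_{\zeta_0}$ belongs to a continuous family of neutral valuations $v_\zeta$, where $\zeta$ ranges over a neighbourhood of $\zeta_0$ in a real vector space with a rational structure. For rational $\zeta$, a multiple of $v_\zeta$ is $\Z$-valued. There is a linear function $w$ with $w(\zeta)=W(v_\zeta)$ for rational $\zeta$ and for $\zeta=\zeta_0$. If $v$ is $T$-invariant, so are the $v_\zeta$.
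\item We have $\Phi^C_k(v)\leq W(v)$ whenever $H_k$ is ample, with equality for $k\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first explain why Theorem \ref{thm:K} applies over $\K$. By \eqref{eq:extension} and K-semistability, every extension $\bar v$ of $v$ satisfies $S(\bar v)=A(\bar v)=S_\eta(v)$. So $\cF_{\bar v}$ contains $\cF_v\otimes\bar\K$ and has the same volume, which means that these filtrations are at $d_1$-distance zero. Since $d_1$ separates valuations \cite[Corollary E]{BJ25}, the extension $\bar v$ is unique. It is therefore Galois invariant, and $\cF_{\bar v}=\cF_v\otimes\bar\K$. In particular, the algebra $\gr_vR$ is finitely generated, where $R$ is the anticanonical ring of $X_\eta$. Choose $f_1,\dots,f_l\in R$ whose initial forms are homogeneous generators. If $v$ is $T$-invariant, choose them to be weight vectors.

(i) By Theorem \ref{thm:K}(i), $v$ gives a special test configuration of $X_\eta$ with K-semistable central fibre. By Theorem \ref{thm:K}(iii), this extends over every codimension one point of $B$, and hence over an open set $B'$ whose complement has codimension at least two. The direct images of the anticanonical multiples on this family are locally free, so they are the Rees modules of the saturated filtrations $\cF_v\cR_r$, shifted by $-rA(v)$. We extend the family over all of $B$ by taking the normalised Proj of the algebra generated by one such Rees module of sufficiently divisible degree. This defines $(\X^v,\cH^v)$.

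The general fibre has $\DF=0$, so $W_0=0$ and $L^n\cdot(\cH^v)^{m+1}=0$. The curve $C$ lies in $B'$. Computing the Euler characteristic of the Rees module on $C\times\PP^1$ gives $\chi(\X^v_C,r\cH^v)=d_r(v)+O(r^{m+1})$. Hence
\[W(v)=-\frac1{m+2}\,L^{n-1}\cdot(\cH^v)^{m+2},\]
and \eqref{eq:W1} gives the formula for $W_1$.

For large $k$, the filtration defined by $(\X^v,\cH^v+kL)$ is contained in the shift of $\cF_v$, because the two agree over $\eta$ and $\cF_v$ is saturated. Comparing volumes,
\[-\Phi_k(v)\geq\frac{(\cH^v+kL)^{N+1}}{N+1}.\]
Expanding the right side in $k$ gives \eqref{eq:upper}.

We record one more fact. By Theorem \ref{thm:K}(iv), there is an integer $r_0$, independent of $v$, such that $r_0\cH^v$ is Cartier on $\X^v_C$. The higher cohomology of its positive multiples vanishes on the fibres, by Kawamata--Viehweg vanishing. By equivariant Riemann--Roch,
\begin{equation}\label{eq:polynomial}
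d_r(v)\text{ is a polynomial of degree at most }m+2\text{ in }r\in r_0\Z_{>0}.
\end{equation}

(ii) Let $M$ be the value group of $v$, a lattice, and let $\zeta_0\in\Hom(M,\R)$ be its inclusion in $\R$. Since $v$ is quasi-monomial, perturbing its weights gives quasi-monomial valuations $v_\zeta$ for $\zeta$ near $\zeta_0$. By \cite[Lemma 2.10]{LX18}, for $\zeta$ close enough to $\zeta_0$ the initial forms of the $f_i$ identify $\gr_{v_\zeta}R$ with $\gr_vR$. Thus each $R_r$ has a basis of monomials $s_i$ in the $f_i$ which diagonalises every $v_\zeta$, with $v_\zeta(s_i)=\zeta(\alpha_i)$ for fixed $\alpha_i\in M$. In particular $v_\zeta$ is defined over $\K$, and it is $T$-invariant if $v$ is.

Both $A(v_\zeta)$ and $S_\eta(v_\zeta)$ are linear in $\zeta$. Their difference is nonnegative and vanishes at $\zeta_0$, so every $v_\zeta$ is neutral.

Fix $r$. Since $\zeta_0$ is injective, the numbers $\zeta(\alpha_i)$ are ordered in the same way for all $\zeta$ sufficiently near $\zeta_0$. The flag of subsheaves of $\cR_r$ is then independent of $\zeta$, so $d_r(v_\zeta)$ is linear near $\zeta_0$. For rational $\zeta$, property \eqref{eq:polynomial} holds by homogeneity. It expresses $W(v_\zeta)$ as a fixed linear combination of $d_{r_0}(v_\zeta),\dots,d_{(m+3)r_0}(v_\zeta)$, and near $\zeta_0$ this combination is a linear function $w$. Each $d_r(v_\zeta)$ is continuous at $\zeta_0$, so \eqref{eq:polynomial} also holds for $v$. Hence $W(v)$ exists and equals $w(\zeta_0)$.

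(iii) For $\cG=\cF_v^\lambda\cR_r$, Riemann--Roch on $C$ gives
\[h_C(\cG(rk))\geq\chi(C,\cG(rk))=\deg\cG+\rk\cG\,\big(rk(L^n)+1-g(C)\big).\]
Integrate over $\lambda$ and use $S_\eta(v)=A(v)$, together with
\begin{gather*}
\deg\cR_r=\frac{r^{m+1}}{(m+1)!}(H_0^{m+1}\cdot L^{n-1})+O(r^m),\\
H_k^{m+1}\cdot L^{n-1}=H_0^{m+1}\cdot L^{n-1}+(m+1)k(L^n)V.
\end{gather*}
This gives $\Phi_k^C(v)\leq W(v)$, with equality if $H^1(C,\cG(rk))=0$ for all $\lambda$ and all large $r$.

After multiplying the $f_i$ by elements of $\K$, we may assume that they are sections of multiples of $H_{k_1}$, for some $k_1$. Their monomials then generate each $\cG(rk_1)$ at the generic point. The required vanishing therefore holds for $k>k_1$.
\end{proof}

\subsection{Comparison of degenerations}

A degeneration with $W_0=0$ may be arbitrarily singular over special points of $B$. We show that such behaviour strictly increases $W_1$. The proof uses the following consequence of the inequalities of Lech and Teissier.

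\begin{lemma}\label{lem:Lech}
Let $R$ be a regular local ring of dimension two, and let $M\subset R^\rho$ have finite colength $\ell$. The zeroth Fitting ideal $I$ of $R^\rho/M$ has multiplicity $e(I)\leq2\rho\ell$.
\end{lemma}

\begin{proof}
Let $I_j$ be the image of $M\cap R^j$ under the $j$th coordinate. Then $\ell=\sum_j\operatorname{length}(R/I_j)$. Taking determinants of triangular matrices gives $I_1\cdots I_\rho\subset I$. By Teissier's Minkowski inequality \cite[Example 1.6.9]{Laz},
\[e(I)\leq\Big(\sum_je(I_j)^{1/2}\Big)^2\leq\rho\sum_je(I_j).\]
Finally, $e(I_j)\leq2\operatorname{length}(R/I_j)$ by Lech's inequality \cite{Lec}.
\end{proof}

\begin{proposition}\label{prop:comparison}
Let $(\X,\cH)$ be a fibration degeneration with $W_0=0$. Then it agrees over $\eta$ with $\X^v$, for a $\Z$-valued neutral valuation $v$, and
\[W_1(\X,\cH)\geq W_1(\X^v,\cH^v).\]
If equality holds, then $\X\cong\X^v$ over the complement of a subset of $B$ of codimension at least two.
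\end{proposition}

\begin{proof}
The valuation $v$ is given by Theorem \ref{thm:K}(i). Adding a multiple of $\X_0$ to $\cH$, which does not change $W_1$, we may assume that $\cH=\cH^v$ over $\eta$. Then \eqref{eq:W1} applies, and both invariants can be computed over the general curve $C$. We restrict everything to $C$. Thus $\X$ and $\X^v$ are normal varieties over the surface $\Sigma=C\times\PP^1$, and they agree outside a finite set $\Sigma_0\subset\Sigma$.

\smallskip
\emph{Step 1: an intersection formula.} Choose a sequence of point blow-ups $\Sigma'\to\Sigma$ over $\Sigma_0$ such that the strict transform $\X'\subset\X\times_\Sigma\Sigma'$ is flat over $\Sigma'$. Let $\Y$ be the normalised graph of $\X'\dashrightarrow\X^v$, with its morphism $f:\Y\to\Sigma'$. Let $P$ and $Q$ be the pullbacks of $\cH$ and $\cH^v$ to $\Y$. Then
\[Q-P=Z=\sum_iz_iE_i,\]
where the $E_i$ are the prime divisors of $\Y$ lying over $\Sigma_0$. They are exceptional over $\X^v$, since $\X^v\to\Sigma$ is equidimensional. As $-Z$ is nef over $\X^v$, the negativity lemma gives $Z\geq0$.

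Put $a_i=E_i\cdot P^{m+1}\geq0$ and $A_i=A_{\X^v}(E_i)$. We have $K_{\Y/\Sigma}=-Q+\sum_i(A_i-1)E_i$, so \eqref{eq:W1} gives
\begin{equation}\label{eq:difference}
\frac{W_1(\X,\cH)-W_1(\X^v,\cH^v)}{\binom N{n-1}}=\frac{2\,(Q^{m+2}-P^{m+2})}{m+2}+\sum_ia_i(A_i-1-z_i).
\end{equation}
Let $\mathcal M_r\subset\mathcal V_r$ be the direct images of $rP$ and $rQ$ on $\Sigma$. The sheaf $\mathcal V_r$ is locally free, of rank $\rho_r\sim Vr^m/m!$. The quotient $\mathcal V_r/\mathcal M_r$ is supported on $\Sigma_0$. Comparing Euler characteristics, its length is
\[\ell_r=\frac{r^{m+2}}{(m+2)!}(Q^{m+2}-P^{m+2})+O(r^{m+1}).\]
Let $I_r$ be the zeroth Fitting ideal of this quotient.

\smallskip
\emph{Step 2: K-semistability of the fibres.} The restriction of $\ord_{E_i}$ to $\C(\Sigma)$ is $e\ord_F$, where $e\geq1$ and $F$ is a prime divisor over $\Sigma$ with centre in $\Sigma_0$. In particular $A_\Sigma(F)\geq2$. Let $\cO_F$ be the valuation ring of $F$, with uniformiser $\varpi$. Let $\X_F$ be the base change of $\X^v$ to $\cO_F$, and let $Y$ be its special fibre. Since $\X^v\to\Sigma$ is a $\Q$-Gorenstein family,
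\[A_i=A_{(\X_F,Y)}(E_i)+eA_\Sigma(F)\geq A_{(\X_F,Y)}(E_i)+2.\]

Choose a basis $s_j$ of $\mathcal V_r\otimes\cO_F$ such that the elements $\varpi^{n_j}s_j$ form a basis of the image of $\mathcal M_r\otimes\cO_F$. Then $\sum_jn_j=\ord_FI_r$ and $\ord_{E_i}(\varpi^{n_j}s_j)\geq rz_i$. So the divisor $\Delta=\frac1{r\rho_r}\sum_j\operatorname{div}(s_j)$ satisfies
\[\ord_{E_i}\Delta\geq z_i-\frac{\ord_{E_i}I_r}{r\rho_r}.\]
The $s_j$ restrict to a basis on $Y$, which is obtained by a field extension from one of the finitely many K-semistable fibres over $\Sigma_0$. By Theorem \ref{thm:K}(v) and inversion of adjunction, $(\X_F,Y+\delta_r\Delta)$ is log canonical, where $\delta_r\to1$. Hence
\begin{equation}\label{eq:local}
A_i\geq2+\delta_r\Big(z_i-\frac{\ord_{E_i}I_r}{r\rho_r}\Big).
\end{equation}

\smallskip
\emph{Step 3: the Fitting ideals.} For large $r$, the direct image $\mathcal M_r'$ of $r\cH$ under $\X'\to\Sigma'$ is locally free, and is a quotient of $\mathcal M_r\otimes\cO_{\Sigma'}$. It is therefore the image of this sheaf in $\mathcal V_r\otimes\cO_{\Sigma'}$. It follows that $I_r\cO_{\Sigma'}=\cO(-\Gamma_r)$, where $\Gamma_r$ is an exceptional divisor with class $c_1(\mathcal V_r)-c_1(\mathcal M'_r)$. By Riemann--Roch, the numerical class of $\Gamma_r$ satisfies
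\[\Gamma_r=\frac{r^{m+1}}{(m+1)!}\,\Gamma+O(r^m),\qquad\Gamma=f_*(Q^{m+1}-P^{m+1}).\]
The class $f_*Q^{m+1}$ is pulled back from $\Sigma$, so
\[\sum_ia_i\ord_{E_i}I_r=f^*\Gamma_r\cdot P^{m+1}=-\Gamma_r\cdot\Gamma.\]
On the other hand, $-\Gamma_r^2$ is the sum of the multiplicities of $I_r$ at the points of $\Sigma_0$. Lemma \ref{lem:Lech} gives $-\Gamma_r^2\leq2\rho_r\ell_r$. Comparing leading terms, we obtain
\begin{equation}\label{eq:global}
\lim_r\sum_ia_i\frac{\ord_{E_i}I_r}{r\rho_r}=\frac{-\Gamma^2}{(m+1)V}\leq\frac{2\,(Q^{m+2}-P^{m+2})}{m+2}.
\end{equation}

\smallskip
Multiply \eqref{eq:local} by $a_i$, sum over $i$, and let $r\to\infty$. By \eqref{eq:global}, the right side of \eqref{eq:difference} is at least $\sum_ia_i\geq0$. This proves the inequality.

If equality holds, then every $a_i$ vanishes, so every $E_i$ is exceptional over $\X$. As $Z$ is nef over $\X$, the negativity lemma gives $Z\leq0$, and so $Z=0$. Now return to the original base, and consider the divisor $\cH^v-\cH$ on the normalised graph of $\X\dashrightarrow\X^v$. It vanishes over a general $C$, so its image in $B$ has codimension at least two. Away from that image, $\X$ and $\X^v$ are both the relative ample model of the same divisor.
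\end{proof}

Over a curve, this proposition shows that polystability can be tested on the degenerations $\X^v$, as claimed in the introduction.

\subsection{Limits of destabilising valuations}

\begin{proposition}\label{prop:limit}
Let $k_j\to\infty$, and let $v_j$ be horizontal valuations with
\[A(v_j)=1,\qquad\limsup_j\,k_j^{1-n}\,\Phi_{k_j}(v_j)\leq0.\]
If $n\geq2$, assume that the $v_j$ are divisorial. Then there is a neutral valuation $v$ with $A(v)=1$ and $W(v)\leq0$. If all $v_j$ are $T$-invariant and vanish on given rational functions $g_1,\dots,g_d$, then $v$ can be chosen with the same properties.
\end{proposition}

\begin{proof}
\emph{Step 1: a uniform estimate.} Fix $k$ with $H_k$ ample. Since $\beta_\eta\geq0$, Proposition \ref{prop:adiabatic} gives $\limsup_j\Phi^C_k(v_j)\leq0$.

Choose one curve $C$ that is very general for all the $v_j$. Then $X_C=\pi^{-1}(C)$ is smooth. If $n\geq2$, the divisor defining $v_j$ dominates $B$, so by Bertini's theorem it cuts out a prime divisor over $X_C$ with the same log discrepancy. Thus, for any $n$, each $v_j$ induces a valuation on $X_C$ of log discrepancy one. Its filtration is $H^0(C,\cF^\lambda_{v_j}\cR_r(rk)|_C)$, by generic base change and saturation. Lemma \ref{lem:uniform} on $(X_C,H_k)$ now shows that, given $\epsilon>0$,
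\begin{equation}\label{eq:finitelevel}
\liminf_j\sigma_{r,k}(v_j)\geq(H_k^{m+1}\cdot L^{n-1})-\epsilon\qquad\text{for all }r\gg0.
\end{equation}

\smallskip
\emph{Step 2: the limit valuation.} Fix a nonprincipal ultrafilter on the set of indices $j$, and write $\lim^*$ for limits along it. Let $\Omega$ be the corresponding ultrapower of $\C$. A nonzero section $s\in H^0(X,rH_k)\otimes\Omega$ is represented by a sequence $s_j\in H^0(X,rH_k)$. Put
\[v(s)=\lim\nolimits^*v_j(s_j)\in[0,c_0r].\]
This defines a valuation on $X_\Omega$ which is trivial on $\Omega(B)$.

A log smooth pair $(Y,\sum D_i)$ over $X_\Omega$ is represented by a sequence of log smooth pairs $(Y_j,\sum D_{i,j})$ over $X$ with the same discrepancies. The number $v(D_i)$ is determined by the values of $v$ on finitely many sections, so it equals $\lim^*v_j(D_{i,j})$. Hence $\sum_iv(D_i)A(D_i)\leq1$, and so $A(v)\leq1$.

Invariance under $T$ means that $v(s)$ is the minimum of $v$ on the weight components of $s$. This property passes to the limit, as does vanishing on the $g_i$.

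Choose a countable algebraically closed subfield of $\C$ over which $\pi$, $L$, $T$ and the $g_i$ are defined. Both $\Omega$ and $\C$ are algebraically closed of the cardinality of the continuum, so they are isomorphic over this subfield. Through such an isomorphism we regard $v$ as a horizontal valuation on $X$. All the invariants involved are algebraic, and are unaffected.

\smallskip
\emph{Step 3: semicontinuity.} We claim that, for fixed $r$, $k$ and $\lambda$,
\begin{equation}\label{eq:semicont}
h_C(\cF^\lambda_v\cR_r(rk))\geq\lim\nolimits^*h_C(\cF^\lambda_{v_j}\cR_r(rk)).
\end{equation}
By the Grauert--M\"ulich theorem \cite[\S3.1]{HL}, restriction to $C$ increases the maximal slope of a torsion-free sheaf by at most a constant depending on its rank. So there is a number $a$ such that $h_C(\mathcal Q(rk))=0$ whenever $\mathcal Q$ is torsion-free, has rank at most $\rk\cR_r$, and satisfies $\mu_{\max}(\mathcal Q)<-a$.

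Let $\cG_j$ be the step of the Harder--Narasimhan filtration of $\cF^\lambda_{v_j}\cR_r$ that collects the slopes at least $-a$. Then $h_C(\cG_j(rk))=h_C(\cF^\lambda_{v_j}\cR_r(rk))$. The $\cG_j$ are saturated in $\cR_r$ and have degree bounded below. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, they are points of a Quot scheme of finite type, and a fixed twist makes all of them globally generated.

The sequence $\cG_j$ thus defines an $\Omega$-point of this Quot scheme, that is, a subsheaf $\cG$ of $\cR_r\otimes\Omega$. By constructibility, $h_C(\cG(rk))=\lim^*h_C(\cG_j(rk))$. A twist of $\cG$ is generated by sections represented by sequences of sections of the same twist of $\cG_j$. Hence $\cG\subset\cF_v^\lambda\cR_r$, which proves \eqref{eq:semicont}.

The functions of $\lambda$ in \eqref{eq:semicont} are monotone, uniformly bounded, and zero for $\lambda>c_0r$. So $\lim^*$ commutes with integration over $\lambda$, and $\sigma_{r,k}(v)\geq\lim^*\sigma_{r,k}(v_j)$. Together with \eqref{eq:finitelevel}, this gives
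\begin{equation}\label{eq:limitbound}
\limsup_r\sigma_{r,k}(v)\geq H_k^{m+1}\cdot L^{n-1}\qquad\text{for every }k\text{ with }H_k\text{ ample}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Fix $k_0$ with $H_{k_0}$ ample. For a subsheaf $\cG\subset\cR_r$ and $k\geq k_0$,
\[h_C(\cG(rk))\leq h_C(\cR_r(rk_0))+r(k-k_0)(L^n)\rk\cG.\]
So, as $k\to\infty$, the left side of \eqref{eq:limitbound} is at most $(m+1)k(L^n)VS_\eta(v)+O(1)$. The right side equals $(m+1)k(L^n)V+O(1)$. We conclude that
\[1\leq S_\eta(v)\leq A(v)\leq1.\]
Thus $v$ is neutral and $A(v)=1$. Now \eqref{eq:limitbound} says that $\Phi_k^C(v)\leq0$ for all $k$, and Proposition \ref{prop:weight}(iii) gives $W(v)\leq0$.
\end{proof}

\subsection{Proof of the correspondence}

Suppose that the fibration is semistable, and let $v$ be the valuation given by Proposition \ref{prop:limit}. In the notation of Proposition \ref{prop:weight}(ii), the linear function $w$ is nonnegative at rational points near $\zeta_0$, while $w(\zeta_0)\leq0$. Therefore $w=0$, that is,
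\begin{equation}\label{eq:zero}
W(v_\zeta)=0\qquad\text{for all rational }\zeta\text{ near }\zeta_0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmE}]
Let $(\X,\cH)$ be a degeneration with $W_0=0$, and let $v$ be its valuation. By Propositions \ref{prop:weight} and \ref{prop:comparison}, $W_1(\X,\cH)\geq2\binom N{n-1}W(v)$.

If solutions exist for arbitrarily large $k$, then $\Phi_k(v)\geq0$ for those $k$ by Theorem \ref{thm:existence}. By \eqref{eq:upper}, $W(v)\geq0$. This proves (ii).

Suppose next that $\delta(\pi,H_k)\geq1+\epsilon/k$ for all large $k$. Since $H_k^N$ grows like $k^n$, \eqref{eq:upper} gives $W(v)>0$ unless $v$ is trivial. So $W_1\geq0$. If $W_1=0$, then $v$ is trivial and equality holds in Proposition \ref{prop:comparison}. Hence the fibration is stable.

Conversely, suppose that the fibration is stable but $\liminf k(\delta(\pi,H_k)-1)\leq0$. Then there are divisorial valuations satisfying the hypothesis of Proposition \ref{prop:limit}. By \eqref{eq:zero}, there is a nontrivial $\Z$-valued neutral valuation whose degeneration has $W_0=W_1=0$. This contradicts stability. Existence and uniqueness of the metric follow from Theorem \ref{thm:existence}.
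\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Clearly (ii) implies (iii). Assume (iii), and let $(\X,\cH)$ be a degeneration with $W_0=0$ and valuation $v$. By Propositions \ref{prop:comparison} and \ref{prop:weight}, and Theorem \ref{thm:existence},
\[W_1(\X,\cH)\geq2W(v)\geq2\Phi_k(v)\geq0.\]
If $W_1=0$, then $\X\cong\X^v$ and $v=\wt_\xi$ is a product valuation. As $v$ is $\Z$-valued, $\xi$ is a one-parameter subgroup, and $\X^v$ is the product degeneration that it induces. This proves (i).

Now assume (i). For $\xi\in\ft$, the function $\beta_\eta(\wt_\xi)$ is linear and nonnegative, so $\wt_\xi$ is neutral. Its subsheaves $\cF^\lambda\cR_r$ are direct summands of $\cR_r$. Hence $H^1(B,\cF^\lambda\cR_r(rk))=0$ for large $r$, whenever $H_k$ is ample. The proof of Proposition \ref{prop:weight}(iii) then gives $\Phi_k(\wt_\xi)=W(\wt_\xi)$. This function of $\xi$ is linear, and by semistability it is nonnegative on one-parameter subgroups. Therefore
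\[\beta_{H_k}(\wt_\xi)=0\qquad\text{for all }\xi\in\ft\text{ and all }k\text{ with }H_k\text{ ample}.\]

Suppose that (ii) fails. By Theorem \ref{thm:existence}(iii), there are $k_j\to\infty$ and $T$-invariant horizontal valuations $v_j$, not of the form $\wt_\xi$ with $\xi\in\ft$, such that $\beta_{H_{k_j}}(v_j)\leq0$. Choose rational functions $g_1,\dots,g_d$ whose weights form a basis of the character lattice of $T$. Replace $v_j$ by its unique twist that vanishes on all the $g_i$. This twist is nontrivial, and by \eqref{eq:betatwist} it has the same value of $\beta_{H_{k_j}}$. Rescale it so that $A(v_j)=1$.

Proposition \ref{prop:limit} now gives a $T$-invariant neutral valuation $v$ with $A(v)=1$, $W(v)\leq0$ and $v(g_i)=0$ for all $i$. By \eqref{eq:zero} and polystability, $v_\zeta$ is a product valuation for every rational $\zeta$ near $\zeta_0$. It is also $T$-invariant. By the conjugation argument in the proof of Theorem \ref{thm:existence}, it equals $\wt_\xi$ for some $\xi\in\ft$, and so it vanishes on $\C(X)^T$. By continuity, $v$ vanishes on $\C(X)^T$ as well.

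Every weight vector in $\C(X)$ is the product of an invariant function and a monomial in the $g_i$. So $v$ vanishes on all weight vectors and, being $T$-invariant, is trivial. This contradicts $A(v)=1$.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:bundle}
Let $X=\PP(E)$, where $E$ is a polystable vector bundle over a curve. A Hermite--Einstein metric on $E$ is projectively flat. It therefore induces a closed form $\omega_{\rm FS}\in c_1(-K_{X/B})$ which, in flat local trivialisations, is pulled back from projective space. Let $\omega_B\in c_1(L)$ be proportional to $\nu$. Then $\omega_{\rm FS}+k\omega_B$ is locally a product metric, and it solves \eqref{eq:FKE} for every $k>0$. By Theorem \ref{thmA}, all solutions arise in this way.
\end{example}

\begin{example}
Let $X\subset\PP^1\times\PP^3$ be the pencil spanned by $x_0^3-x_1x_2x_3$ and a general cubic. Then $X$ is smooth. One fibre has three $A_2$ singularities and a two-dimensional torus of automorphisms, while the others are smooth or nodal. All the fibres are K-polystable, and the smooth ones are K-stable \cite{OSS}. The optimal symplectic connection equation is not defined here. Nevertheless, Corollary \ref{corC} gives a unique fibred K\"ahler--Einstein metric in $c_1(H_k)$ for $k\gg0$, and Theorem \ref{thmD} shows that the fibration is polystable.
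\end{example}

\begin{remark}\label{rem:OSC}
We end with a formal calculation, which is not used above. Suppose that $\pi$ is smooth, that $\nu$ is proportional to $\omega_B^n$, and that the solutions have a $C^\infty$-expansion
\[\omega_k=k\omega_B+\omega_X+k^{-1}dd^c\psi+O(k^{-2}).\]
At leading order, \eqref{eq:FKE} says that $\omega_X$ is fibrewise K\"ahler--Einstein. At the next order, it says that
\[\Lambda_{\omega_B}\omega_X+\operatorname{tr}_{\rm vert}dd^c\psi+\psi\]
is constant on the fibres. On a K\"ahler--Einstein Fano manifold, the operator $\operatorname{tr}dd^c+1$ is self-adjoint, and its kernel consists of the holomorphy potentials of mean zero. So $\Lambda_{\omega_B}\omega_X$ is fibrewise orthogonal to these potentials. This is the optimal symplectic connection equation for Fano fibrations \cite{DS3}.
\end{remark}

\end{document}
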